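# On the geometric fundamental lemma for unitary groups over the integers

Claude

*Autonomous unpublished manuscript*

In [1], Laumon shows that the purity conjecture of Goresky, Kottwitz and MacPherson [2] implies Kottwitz's geometric form of the fundamental lemma for unitary groups. The arithmetic lemma was later proved by Laumon and Ngô [3], and for all Lie algebras by Ngô [4], using perverse sheaves on the Hitchin base. Related endoscopic decompositions are due to Maulik and Shen [5] and to Chen [6]. These comparisons with an endoscopic group use coefficients of characteristic zero, and they hold after localization at a character.

This note proves an integral identity that holds before any localization. We construct a canonical Gysin morphism between the two affine Springer fibers and show that the annihilator of its cone is exactly the ideal generated by
$$\prod_{i\in I_1,\ j\in I_2}(\tau_i-\tau_j)^{r_{ij}}$$
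in the group ring of the lattice. No purity is assumed, and there is no restriction on the characteristic or on the ramification. The result is equivariant, and no other equivariant comparison has a smaller defect. Kottwitz's conjecture follows, with $\mathbb Z_\ell$-coefficients if $\ell$ is odd.

Two ideas come from Laumon [1], [7]: the passage to compactified Jacobians, and the deformation to transversal branches. Our Gysin class is a cohomological relative of the square root Euler classes of [8], [9], [10]. That the top degree cohomology governs the rest is the principle behind Ngô's support theorem. Here it is deduced from a convolution product, with no use of weights or of the decomposition theorem. Convolution on compactified Jacobians is studied in [11], and vanishing cycles are used in [5] for another purpose.

## 1. The geometric fundamental lemma

We keep the setting of [1]. Let $k$ be an algebraically closed field, $\mathcal O_F=k[[\varpi]]$ and $F=k((\varpi))$. Let $(P_i)_{i\in I}$ be finitely many distinct monic irreducible separable polynomials in $\mathcal O_F[x]$, each congruent to a power of $x$ modulo $\varpi$. Put $E_i=F[x]/(P_i)$ and let $\gamma$ be multiplication by $x$.

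For $J\subset I$, let $X_J$ be the reduced scheme of $\gamma$-stable $\mathcal O_F$-lattices in $E_J=\prod_{i\in J}E_i$. The torus $T_J=\mathbb G_m^J$ acts on it by scalars. The group $\Lambda_J=\mathbb Z^J$ acts freely, through the inverses of chosen uniformizers of the $E_i$. The quotient $Z_J=X_J/\Lambda_J$ is projective and irreducible, of dimension $\delta_J=\dim_k\mathcal O_{E_J}/\mathcal O_F[\gamma]$ (see [12], [7]). We also have $Z_J=X_J^0/\Lambda_J^0$, where $X_J^0$ is the connected component of the lattice $\mathcal O_F[\gamma]$ and $\Lambda_J^0$ is the kernel of the sum map.

Fix a nontrivial partition $I=I_1\amalg I_2$ and put
$$r_{ij}=\dim_k\mathcal O_F[x]/(P_i,P_j),\qquad r=\sum_{i\in I_1,\,j\in I_2}r_{ij}.$$
Write $Z=Z_I$, $T=T_I$ and $\delta=\delta_I$. Direct sum of lattices embeds $Z'=Z_{I_1}\times Z_{I_2}$ in $Z$ with codimension $r$.

Let $\Omega=\mathbb Z/N$, with $N$ invertible in $k$. If $k=\mathbb C$ we also allow $\Omega=\mathbb Z$, with the classical topology. Let $R$ be a commutative noetherian $\Omega$-algebra and $\kappa:\Lambda_I\to R^\times$ a character, with values $\kappa_i$ on the standard basis. It defines a $T$-equivariant local system $\mathcal L$ of rank one on $Z$. Its sections are the locally constant functions $\varphi$ on $X_I$ with $\varphi(\nu M)=\kappa(\nu)\varphi(M)$. Put
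$$K=R\Gamma(Z,\mathcal L),\qquad K'=R\Gamma(Z',\mathcal L)[-2r](-r),\qquad \Delta=\prod_{i\in I_1,\,j\in I_2}(\kappa_i-\kappa_j)^{r_{ij}}.$$

We regard $K$ and $K'$ as objects of the equivariant derived category $D(BT,R)$, so a morphism between them acts on both ordinary and equivariant cohomology. In a fixed range of degrees, morphisms in this category can be computed on $(\mathbb P^m)^I$ for large $m$.

In Section 3 we construct a canonical $T$-equivariant class $\theta\in H^{2r}_{Z'}(Z,\Omega(r))$, compatible with change of $\Omega$. Cup product with $\theta$ is the *Gysin morphism* $g:K'\to K$.

**THEOREM 1.1.** — *(i) There is a morphism $h:K\to K'$ in $D(BT,R)$ such that*
$$g\circ h=\Delta\cdot\mathrm{id}_K,\qquad h\circ g=\Delta\cdot\mathrm{id}_{K'}.$$
*(ii) The $R$-module $H^{2\delta}(Z,\mathcal L)$ is free of rank one, and the image of $g$ in it is $\Delta\cdot H^{2\delta}(Z,\mathcal L)$.*

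*(iii) The annihilator in $R$ of the cone of $g$ is $\Delta R$. In particular, $g$ is an isomorphism if and only if $\Delta$ is invertible.*

In the universal case $R=\Omega[\Lambda_I]=\Omega[\tau_i^{\pm1}]$, $\kappa_i=\tau_i$, the theorem compares $R\Gamma_c(X_I,\Omega)$ with $R\Gamma_c(X_{I_1}\times X_{I_2},\Omega)$.

**COROLLARY 1.2.** — *Let $\ell$ be a prime invertible in $k$.*

*(a) Let $\kappa_i=1$ on $I_1$ and $\kappa_i=-1$ on $I_2$, and take coefficients in $\mathbb Z_\ell$. The canonical map*
$$g:H^{\bullet-2r}(Z_{I_1}\times Z_{I_2},\mathbb Z_\ell)(-r)\longrightarrow H^\bullet(Z_I,\mathcal L)$$
*is bijective if $\ell\neq2$. If $\ell=2$, its kernel and cokernel are killed by $2^r$, and its cokernel in degree $2\delta$ is $\mathbb Z/2^r$. In particular, Conjecture 1.2 of [1] is true.*

*(b) Let $\kappa$ be any character with values in a field of characteristic $\ell$, or any $\overline{\mathbb Q}_\ell$-valued character whose values are $\ell$-adic units. Let $J_1,\dots,J_p$ be the fibers of $i\mapsto\kappa_i$, and put $d=\delta_I-\sum_a\delta_{J_a}$. Then*
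$$H^{\bullet-2d}(Z_{J_1}\times\dots\times Z_{J_p})(-d)\cong H^\bullet(Z_I,\mathcal L).$$

For every $\gamma$, the factor $\Delta$ is optimal among all equivariant morphisms.

**THEOREM 1.3.** — *Take the universal character, with $\Omega=\mathbb F_\ell$ or $\mathbb Z$. If $g':K'\to K$ and $h':K\to K'$ are morphisms in $D(BT,R)$ with $h'g'=a\cdot\mathrm{id}$ for some $a\in R$, then $\Delta$ divides $a$.*

## 2. A Gysin class for isotropic normal cones

In this section, spaces are algebraic spaces of finite type over $k$.

Let $U$ be a vector bundle of rank $r$ on a space $Y$. On $V=U\oplus U^\vee$ consider the function $q(u,v)=\langle u,v\rangle$, and put $V_0=q^{-1}(0)$. The vanishing cycles $R\Phi_q\Omega$ are supported on the zero section and commute with base change on $Y$. They are given by the reduced cohomology of the affine quadrics $q=1$ [13, XV, 2.2]. These quadrics form an affine bundle over $U-Y$, so
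$$R\Phi_q\Omega=\Omega_Y(-r)[1-2r].$$
The triangle $R\Phi_q\Omega[-1]\to\Omega\to R\Psi_q\Omega$ therefore defines a class
$$\theta_0\in H^{2r}_Y(V_0,\Omega(r)).$$

Locally on $Y$, the generator of the vanishing cycles is pulled back from $U-Y$ to the whole open set $u\ne0$. Hence $\theta_0|_U$ is the coboundary of this generator. We normalize its sign so that $\theta_0|_U$ is the Thom class of $U$.

If $Y$ is a point and $q=\sum u_av_a$, exchanging one $u_a$ with $v_a$ exchanges the two families of maximal isotropic subspaces. It therefore acts by $-1$ on the vanishing cycles [13, XII, §3]. Consequently:

(2.1) *On a maximal isotropic coordinate subspace having $p$ of the $v_a$ among its coordinates, $\theta_0$ is $(-1)^p$ times the class of the origin.*

Now let $\iota:Y\hookrightarrow X$ be a closed immersion with ideal $\mathcal I$ and normal cone $\mathcal N$. An *isotropic structure* on $\iota$ is a bundle $U$ as above, together with a surjection $V^\vee\to\mathcal I/\mathcal I^2$ that sends $q$ to zero in $\mathcal I^2/\mathcal I^3$. It embeds $\mathcal N$ in $V_0$.

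Let $\widetilde X\to\mathbb A^1$ be the deformation to the normal cone, with fiber $X$ at $s=1$ and fiber $\mathcal N$ at $s=0$. It is affine over $X$. For its natural $\mathbb G_m$-action, the fixed locus is $Y$, and the attracting and repelling loci are $\mathcal N$ and $Y\times\mathbb A^1$. Braden's hyperbolic localization theorem, in the form [14, Theorem B], thus says that the left restriction map in
$$H^\bullet_Y(\mathcal N)\xleftarrow{\ \sim\ }H^\bullet_{Y\times\mathbb A^1}(\widetilde X)\longrightarrow H^\bullet_Y(X)$$
is bijective. We define $\theta\in H^{2r}_Y(X,\Omega(r))$ as the image of $\theta_0|_{\mathcal N}$.

Isotropic structures and their classes pull back along any morphism $X'\to X$. By homotopy invariance on $Y\times\mathbb A^1$, we have
$$\theta|_Y=c_r(U).\tag{2.2}$$

**LEMMA 2.1.** — *Let $W$ be smooth and let $W'\subset W$ be smooth and closed of codimension $2r$, with ideal $\mathcal J$. Let $w\in\mathcal J^2$ be a function that is smooth outside $W'$ and induces a nondegenerate quadratic form on the normal bundle. Let $X\to w^{-1}(0)$ be a morphism and $\iota:Y\to X$ the inverse image of $W'$. Suppose the pullback of the quadratic normal bundle to $Y$ is identified with $U\oplus U^\vee$. For the resulting isotropic structure, there is a distinguished triangle*
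$$\iota_*\Omega[-2r](-r)\xrightarrow{\ \theta\ }\Omega\longrightarrow (R\Psi_w\Omega)|_X\longrightarrow .$$

*Proof*: Locally, write $w$ as a quadratic form in $2r$ generators of $\mathcal J$, with coefficients in $\mathcal O_W$. A nondegenerate form of even rank is étale locally hyperbolic, in every characteristic. So étale locally near $W'$ we have $w=\sum u_av_a$, with $(u,v):W\to\mathbb A^{2r}$ smooth.

On the deformation $\widetilde W$ to the normal bundle, put $\widetilde w=w/s^2$. The map $(s,u/s,v/s)$ is smooth, and $\widetilde w=q(u/s,v/s)$. Thus $R\Phi_{\widetilde w}\Omega$ is a local system of rank one on $W'\times\mathbb A^1$, placed in degree $2r-1$ and constant along $\mathbb A^1$. Moreover, the vanishing cycle triangle of $\widetilde w$ restricts to that of $w$ at $s=1$, and to that of the normal quadratic form at $s=0$.

Pull this triangle back along $\widetilde X\to\widetilde w^{-1}(0)$. The bundle $U$ trivializes the local system on $Y\times\{0\}$, hence on $Y\times\mathbb A^1$. The boundary map becomes a class in $H^{2r}_{Y\times\mathbb A^1}(\widetilde X,\Omega(r))$ whose restriction at $s=0$ is $\theta_0|_{\mathcal N}$. Its restriction at $s=1$ is $\theta$ by definition. □

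In particular, if $Y$ is the zero scheme of a map $(u,v):X\to\mathbb A^{2r}$ with $q(u,v)=0$, then $\theta=(u,v)^*\theta_0$.

## 3. The Gysin class of the Springer fibers

Put $Q_\alpha=\prod_{i\in I_\alpha}P_i$ and $P=Q_1Q_2$, and let
$$A=k[[\varpi,x]]/(P),\qquad \mathcal O_D=k[[\varpi,x]]/(Q_1,Q_2).$$
The ring $\mathcal O_D$ is local and Gorenstein, of length $r$. Choose a linear form $\lambda:\mathcal O_D\to k$ that is nonzero on the socle. Its kernel contains no nonzero ideal. We write $\Phi^*$ for the adjugate of a square matrix $\Phi$.

A lattice $M_\alpha\in X_{I_\alpha}(k)$ is the cokernel of a square matrix $\Phi_\alpha$ over $k[[\varpi,x]]$ with determinant $Q_\alpha$, for example $x-\gamma$. Taking Ext over $k[[\varpi,x]]$, put
$$U=\mathrm{Ext}^1(M_2,M_1)=\mathrm{Mat}/(\Phi_1\mathrm{Mat}+\mathrm{Mat}\,\Phi_2),\qquad U'=\mathrm{Ext}^1(M_1,M_2).$$
Using $\Phi_\alpha=x-\gamma$, one sees that $U$ is the cokernel of $\mathrm{ad}\,\gamma$ on $\mathrm{Hom}_{\mathcal O_F}(M_2,M_1)$. The determinant of this map is the resultant of $Q_1$ and $Q_2$, up to sign. So $U$ and $U'$ have dimension $r$. Define a pairing $U\times U'\to\mathcal O_D$ by
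$$\{b,b'\}=\mathrm{tr}(\Phi_1^*\,b\,\Phi_2^*\,b')=P\cdot\mathrm{tr}(\Phi_1^{-1}b\,\Phi_2^{-1}b').$$
It does not depend on the presentations, since any two differ by changes of bases and identity blocks.

**LEMMA 3.1.** — *(a) The pairing $\lambda\{b,b'\}$ is perfect.*

*(b) Let $M\in X_I(k)$ and $\Phi=x-\gamma$. If all entries of $\Phi^*$ lie in $(Q_1,Q_2)$, then $M\in X_{I_1}\times X_{I_2}$.*

*Proof*: (a) Suppose $\lambda\{b,b'\}=0$ for all $b'$. The elements $\{b,b'\}$ form an ideal of $\mathcal O_D$, so they vanish. Thus $\Phi_1^*b\,\Phi_2^*=Q_1a_1+Q_2a_2$ for some matrices $a_1,a_2$, and
$$Q_1Q_2\,b=Q_1\Phi_1a_1\Phi_2+Q_2\Phi_1a_2\Phi_2 .$$
Since $Q_1$ and $Q_2$ are coprime, $Q_2$ divides $\Phi_1a_1\Phi_2$. Multiplying by $\Phi_1^*$ shows that $a_1\Phi_2=Q_2a_1'$ for some $a_1'$. Likewise $\Phi_1a_2=Q_1a_2'$. Hence $b=\Phi_1a_1'+a_2'\Phi_2$ is zero in $U$.

(b) Write $\Phi^*=Q_2a_1+Q_1a_2$. Multiplying by $\Phi$ gives $\Phi a_\alpha=Q_\alpha e_\alpha$ for matrices with $e_1+e_2=1$. So every element of $M=\mathrm{coker}\,\Phi$ is the sum of an element killed by $Q_1$ and an element killed by $Q_2$. □

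Let $S$ be a finitely generated $k$-algebra. A *family* over $S$ is a finite projective $S[[\varpi]]$-module $M$ with an endomorphism $\gamma$ whose characteristic polynomial $\chi$ is congruent to $P$ modulo the nilradical of $S$.

Over $S((\varpi))$, the factorization $P=Q_1Q_2$ lifts uniquely to a factorization of $\chi$ into monic polynomials. This gives a projector $e$, which is a polynomial in $\gamma$. Let $\mathcal I\subset S$ be the ideal generated by the coefficients of the polar part of $e$, and let $Y$ be its zero scheme.

Over $Y$ we have $M=M_1\oplus M_2$. The cokernels of $\mathrm{ad}\,\gamma$ on $\mathrm{Hom}(M_2,M_1)$ and $\mathrm{Hom}(M_1,M_2)$ are vector bundles $U$ and $U'$ of rank $r$ on $Y$. Indeed, these maps become invertible after inverting $\varpi$, so they remain injective over every quotient of $S/\mathcal I$.

Locally on $S$, lift bases of $M_1$ and $M_2$ to a basis of $M$. Then
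$$x-\gamma=\begin{pmatrix}\Phi_1&b\\ b'&\Phi_2\end{pmatrix},\qquad b\equiv b'\equiv0\pmod{\mathcal I}.$$
Changing the lift changes $b$ and $b'$ modulo $\mathcal I^2$ by commutators with $\gamma$. So $(b,b')$ defines a canonical map
$$\rho:(U\oplus U')^\vee\to\mathcal I/\mathcal I^2 .$$
With $\chi_\alpha=\det\Phi_\alpha$, the Schur complement formula gives
$$\chi\equiv\chi_1\chi_2-\mathrm{tr}(\Phi_1^*\,b\,\Phi_2^*\,b')\pmod{\mathcal I^3}.\tag{3.1}$$

**LEMMA 3.2.** — *The map $\rho$ is surjective. If $\chi=P$, and $U'$ is identified with $U^\vee$ by Lemma 3.1, then $\rho$ is an isotropic structure.*

*Proof*: For the first claim, we may divide by the inverse image in $\mathcal I$ of the image of $\rho$, and so assume $\mathcal I^2=0$ and $\rho=0$. Then $b$ and $b'$ are commutators of $\gamma$ with matrices having entries in $\mathcal I[[\varpi]]$, and a change of basis makes $\gamma$ block diagonal. The block projector commutes with $e$ and is congruent to it modulo nilpotents, so the two are equal. Hence $\mathcal I=0$.

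Suppose $\chi=P$. Then $P\equiv\chi_1\chi_2$ modulo $\mathcal I^2$, so $\beta_\alpha=\chi_\alpha-Q_\alpha$ vanishes modulo $\mathcal I^2$ by uniqueness of the factorization. By (3.1), the trace term is $\beta_1Q_2+\beta_2Q_1$ modulo $\mathcal I^3$. Thus $\{b,b'\}=0$ in $\mathcal O_D\otimes\mathcal I^2/\mathcal I^3$. □

These constructions commute with base change and with isomorphisms of families. Apply them to the universal lattice on $X_I$, which is equivariant under $\Lambda_I\times T$. The resulting subscheme $Y$ has support $X_{I_1}\times X_{I_2}$. Its isotropic structure descends to $Z$, and to the bundles with fiber $Z$ over $(\mathbb P^m)^I$. This defines the equivariant class $\theta$ of Section 1.

The class does not depend on $\lambda$. Indeed, the admissible forms $\lambda$ make up a connected open subset of an affine space, and the construction can be performed on the product with that parameter space.

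## 4. Globalization and deformation

*In Sections 4 to 6, the ring $R$ is finite and $\Omega=\mathbb Z/N$.* Let $K''$ be the cone of $g$. We shall prove:

- **(A)** assertion (ii) of Theorem 1.1;
- **(B)** $\Delta\cdot\mathrm{id}_{K''}=0$ in $D(BT,R)$.

By [7, §2], there is an integral projective curve $C$, normalized by $\mathbb P^1$, with a single singular point $c$ and with $\widehat{\mathcal O}_{C,c}=A$. Choose a coordinate $t$ on $\mathbb P^1$ for which the points $t_i$ above $c$ are finite. Let $W_0$ be the compactified Jacobian of $C$ in degree zero. Gluing a lattice to $\mathcal O_{C-c}$ induces a universal homeomorphism (loc. cit.)
$$X_I^0/\sigma_1(\Lambda_I^0)\longrightarrow W_0,\qquad \sigma_1(\nu)=\prod_i(t-t_i)^{-\nu_i}\in E_I^\times .$$

The universal sheaf, rigidified at $\infty$ and completed at $c$, is a $T$-equivariant family on $W_0$ which pulls back to the universal lattice. So we have $Y\subset W_0$, $\theta$ and $\mathcal L$ on $W_0$.

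**LEMMA 4.1.** — *It suffices to prove (A) and (B) with $(Z,Z')$ replaced by $(W_0,Y)$.*

*Proof*: Let $\sigma_0:\Lambda_I^0\to E_I^\times$ be the homomorphism given by the uniformizers. On a basis of $\Lambda_I^0$, put $\sigma_s=(1-s)\sigma_0+s\sigma_1$. The valuations of these elements are constant on an open set $L\subset\mathbb A^1$ containing $0$ and $1$. We obtain an action of $\Lambda_I^0$ on $X_I^0\times L$. It permutes the irreducible components freely, with finitely many orbits, and each component is projective over $L$. The quotient is therefore an algebraic space proper over $L$.

Section 3 defines $\theta$ on this quotient. The quotient, its subspace $Y$ and the local system $\mathcal L$ are étale locally constant along $L$. By properness and local acyclicity, $K'$, $K$ and $K''$ extend to complexes with locally constant cohomology on $L\times(\mathbb P^m)^I$. The direct image of $R\mathcal Hom(K'',K'')$ on $L$ also has locally constant cohomology. So (A) and (B) hold at $s=0$ if they hold at $s=1$. □

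Let $\mathcal C\to B$ be an algebraic versal deformation of $C$, with base point $0$. The base $B$ is smooth and the generic curve is smooth. We freely replace $B$ by connected étale neighborhoods of $0$. Let $f:W\to B$ be the relative compactified Jacobian. We use the following facts, for which see [15, §A] and, in any characteristic, [16, Theorem C and §§4–5].

- The morphism $f$ is projective and flat, with integral fibers of dimension $\delta$, and $W$ is smooth over $k$.
- The relative Jacobian $W^\circ\subset W$ is open, is smooth over $B$, and acts on $W$.
- If a point of $W_0$ has completed stalk $M$ at $c$, every first order deformation of the pair $(A,M)$ is induced, up to isomorphism, by a tangent vector to $W$ at that point. Likewise, every first order deformation of $A$ comes from $T_0B$.

Near $c$, embed $\mathcal C$ as a divisor in a smooth $B$-scheme $\Sigma$ of relative dimension two. Lift $\varpi$ and $x$ to formal coordinates on $\Sigma$. By Weierstrass preparation, $\mathcal C$ has a monic equation $\mathbf P\in\widehat{\mathcal O}_{B,0}[[\varpi]][x]$ lifting $P$. Let $\mathfrak m$ be the maximal ideal of $\widehat{\mathcal O}_{B,0}$. Since $P$ and its partial derivatives lie in $\mathfrak d=(Q_1,Q_2)$, versality shows that
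$$\mathrm{ks}:T_0B\to\mathcal O_D,\qquad \xi\mapsto\xi(\mathbf P),$$
is surjective.

**LEMMA 4.2.** — *After shrinking $B$, there is a function $\mu$ on $B$ with $d\mu_0=-\lambda\circ\mathrm{ks}$ and the following property. Let $\phi:\widehat{\mathcal O}_{B,0}/\mathfrak m^j\to S$ be a map to a finitely generated $k$-algebra. If $\phi(\mathbf P)$ is a product of two factors congruent to $Q_1$ and $Q_2$ modulo nilpotents, then $\phi(\mu)=0$.*

*Proof*: Near the complete intersection $D=\mathrm{Spec}\,\mathcal O_D$, the scheme $\mathrm{Hilb}^r(\Sigma/B)$ is smooth over $B$. There the quotients $\mathcal O/\mathcal I_{\mathfrak z}^2$, for $\mathfrak z$ in the Hilbert scheme, form a bundle of rank $3r$. The equation of $\mathcal C$ is a section of this bundle. Let $B'$ be its zero scheme.

Take the tangent vector given by $\xi\in T_0B$ and the ideal $(Q_1-\varepsilon a_1,Q_2-\varepsilon a_2)$, with $a_\alpha\in\mathcal O_D$. The derivative of the section along it is
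$$\xi(\mathbf P)+a_1Q_2+a_2Q_1\in k[[\varpi,x]]/\mathfrak d^2 .$$
Now $\mathfrak d/\mathfrak d^2$ is free over $\mathcal O_D$ on $Q_1,Q_2$. So this derivative is surjective, and its kernel projects isomorphically onto $\ker(\mathrm{ks})$.

After étale localization, $B'$ is thus a smooth closed subscheme of $B$ with tangent space $\ker(\mathrm{ks})$. Choose $\mu$ in its ideal, with the required differential. To check the last property, we may assume $S$ is local artinian. The two factors then define a flat deformation $\mathfrak z$ of $D$ with $\phi(\mathbf P)\in\mathcal I_{\mathfrak z}^2$, which is an $S$-point of $B'$. □

**PROPOSITION 4.3.** — *After shrinking $B$, the function $w=\mu\circ f$ and its critical scheme $W'$ satisfy the hypotheses of Lemma 2.1 with $X=W_0$. The resulting subscheme $Y$ and its isotropic structure are those of Section 3.*

*Proof*: Restrict the universal sheaf to an affine open $\mathrm{Spec}\,S$ of an infinitesimal neighborhood of $W_0$, and complete it along $c$. The result is $S$-flat, and $\varpi$ is injective on its fibers, so it is finite projective over $S[[\varpi]]$. Since the sheaf is invertible away from $c$, the characteristic polynomial of $x$ is $\mathbf P$. We thus have a family. In the limit, Section 3 gives an ideal $\mathcal I$ and a surjection $\rho$ on the formal completion of $W$ along $W_0$.

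*First order.* Take a point of $W_0$, with module $M$ and $\Phi=x-\gamma$. Every deformation $\gamma+\varepsilon\dot\gamma$ comes from a tangent vector to $W$, up to a change of coordinates $1+\varepsilon\partial$ of $k[\varepsilon][[\varpi,x]]$. Such a change modifies the derivative of the equation by an element of $\mathfrak d$. So $dw$ takes all the values
$$\lambda\bigl(\mathrm{tr}(\Phi^*\dot\gamma)\bigr),\qquad\dot\gamma\in\mathrm{End}_{\mathcal O_F}(M)$$
(compare [15, §C]). These traces form an ideal of $\mathcal O_D$, because $x\Phi^*\equiv\gamma\Phi^*$ modulo $P$. By Lemma 3.1(b), $dw\neq0$ at every point of $W_0-Y$.

At a point of $Y$ we may take $\Phi$ block diagonal. Then $\partial\Phi$ is block diagonal too, so the change of coordinates does not affect the classes in $U\oplus U'$. The map from the tangent space of $W$ to $U\oplus U'$ is therefore surjective. Since $\rho$ is surjective, $\mathcal I$ is generated at this point by $2r$ functions with independent differentials. Hence $\rho$ is an isomorphism.

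*Second order.* By (3.1), $\mathbf P$ factors modulo $\mathcal I^2$, so $w\in\mathcal I^2$ by Lemma 4.2.

Now divide $S$ by $\mathcal I^3+\mathfrak m\mathcal I^2$. Let $\mathfrak n$ be the image of $\mathcal I^2$, and let $\phi:\widehat{\mathcal O}_{B,0}\to S$ be the structure map. Choose $\xi\in T_0B\otimes\mathfrak n$ with $\mathrm{ks}(\xi)=\{b,b'\}$. Since $\mathfrak n$ is killed by $\mathcal I+\mathfrak m$, the map $\phi+\xi$ is a ring homomorphism. By (3.1), there are $\beta_1,\beta_2\in\mathfrak n[[\varpi]][x]$ with
$$(\phi+\xi)(\mathbf P)=\chi_1\chi_2+\beta_1Q_2+\beta_2Q_1=(\chi_1+\beta_1)(\chi_2+\beta_2).$$
Lemma 4.2 gives $\phi(\mu)+\xi(\mu)=0$, that is,
$$w\equiv\lambda\{b,b'\}\pmod{\mathcal I^3+\mathfrak m\mathcal I^2}.$$

This quadratic form is nondegenerate by Lemma 3.1(a). Hence the partial derivatives of $w$ generate $\mathcal I$. All the assertions now hold along $W_0$. As $f$ is proper, they hold after shrinking $B$. □

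## 5. A computation in top degree

We use two facts on Hilbert schemes. For a reduced curve with planar singularities, $\mathrm{Hilb}^n$ is reduced of pure dimension $n$, and the sets of $n$ distinct smooth points are dense in it (see [17] and [16, §2]). For $n>2\delta-2$, the Abel map
$$\mathrm{Hilb}^n(C)\to W_0,\qquad \mathfrak z\mapsto\mathcal I_{\mathfrak z}(n\infty),$$
is a projective bundle [18, §8].

The completed ideals form a family on $\mathrm{Hilb}^r(C)$. Each local branch of $\mathrm{Hilb}^r(C)$ at the point $D$ has a *multidegree* $m\in\mathbb N^I$: its general member has $m_i$ points on the $i$-th branch of $C$. A class of degree $2r$ supported at $D$ has a local degree on each branch, given by the trace map on the normalization.

**LEMMA 5.1.** — *The point $D$ is a reduced isolated point of the subscheme $Y$ of $\mathrm{Hilb}^r(C)$. Let $n_m\in\Omega$ be the sum of the local degrees of $\theta$ on the branches of multidegree $m$. Then*
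$$\sum_m n_m\tau^m=\pm\prod_{i\in I_1,\,j\in I_2}(\tau_i-\tau_j)^{r_{ij}}.$$

*Proof*: A tangent vector at $D$ is an ideal with generators $G_\alpha=Q_\alpha-\varepsilon a_\alpha$. In $A[\varepsilon]$, the relations between them are generated by
$$Q_2G_1+\varepsilon a_1G_2=0,\qquad \varepsilon a_2G_1+Q_1G_2=0 .$$
At $D$ we thus have $U=U'=\mathcal O_D$, the pairing is $\lambda(bb')$, and the tangent space maps to $U\oplus U'$ by $(a_1,a_2)$, up to order. This map is injective, which proves the first claim.

Pass to an étale neighborhood of $c$ in the surface $\Sigma_0$ on which the branches of $C$ have equations $f_i$, and which has étale coordinates $z_1,z_2$. Deform each $f_i$ by adding an arbitrary affine function of $z_1,z_2$. Let $L$ be a small connected étale neighborhood of the origin in the parameter space $\mathbb A^{3|I|}$, and put $F_\alpha=\prod_{i\in I_\alpha}f_i$. The component of $\{F_1=F_2=0\}$ through $c$ is finite and flat of degree $r$ over $L$. It defines a section $s\mapsto D_s$ of the relative Hilbert scheme $\mathcal H$ of the curves $F_1F_2=0$.

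Near this section, choose a linear form $\widetilde\lambda$ on the tautological bundle of algebras $\mathcal O_{\mathfrak z}$ that makes multiplication a perfect pairing. We choose it to extend $\lambda$, corrected by the unit $P/F_1F_2$. Then
$$u=F_1|_{\mathfrak z},\qquad v=\widetilde\lambda(F_2\,\cdot\,)$$
are sections of dual bundles with $\langle u,v\rangle=0$. After shrinking $\mathcal H$, their zero scheme is the section $D_s$. By the tangent computation, they induce our isotropic structure over $0\in L$, up to the order of the two summands.

Let $\mathcal H_m\subset\mathcal H$ be the open set of reduced divisors in the smooth locus having $m_i$ points on $\{f_i=0\}$. The $\mathcal H_m$ are disjoint and smooth over $L$, and the complement of their union has fibers of dimension less than $r$. So the $2r$-th direct image with proper supports of $\mathcal H\to L$ is the direct sum of those of the $\mathcal H_m$. The trace maps of the $\mathcal H_m$ send $(u,v)^*\theta_0$ to sections of the constant sheaf $\Omega$ on $L$. We may therefore compute the $n_m$ at a general point $s$.

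Affine functions realize every $1$-jet at every point. So for general $s$ the curves $f_i=0$ are smooth and meet transversally, without triple points. Then $D_s$ consists of $r$ nodes, of which $r_{ij}$ lie on $\{f_i=f_j=0\}$. Étale locally at $D_s$, the Hilbert scheme is the product of these $r$ nodal germs. Under $(u,v)$, its $2^r$ branches map étale to the maximal isotropic coordinate subspaces. By (2.1), each node contributes a factor $\pm(\tau_i-\tau_j)$. □

**PROPOSITION 5.2.** — *Assertion (A) holds.*

*Proof*: Take $n$ large and put $H=\mathrm{Hilb}^n(C)$. Let $Y_H$ be the inverse image of $Y$. Integration along the fibers of the Abel map identifies the map we want with
$$\theta:H^{2n-2r}(Y_H,\mathcal L)(-r)\to H^{2n}(H,\mathcal L).$$

The space $Y$ is irreducible, being the image of the compactified Jacobian of the partial normalization of $C$ that separates $I_1$ from $I_2$. Hence $Y_H$ is irreducible of dimension $n-r$. Let $z=D\cup D'$, where $D'$ consists of $n-r$ distinct points of $C-\{c,\infty\}$. Near $z$, the scheme $H$ is étale locally $\mathrm{Hilb}^r(C)\times\mathbb A^{n-r}$, with the family coming from the first factor. So $z$ is a smooth point of $Y_H$. Its class, tensored with a basis $l$ of $\mathcal L_z$, generates the source.

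Let $\widetilde H$ be the normalization of $\mathrm{Hilb}^n(C-\infty)$. For a reduced divisor $\mathfrak z$ in the smooth locus, put
$$\psi_{\mathfrak z}=\prod_{p\in\mathfrak z}(t-t(p)).$$
Its coefficients are integral over the Hilbert scheme, because $t$ is integral over $C-\infty$ and the universal subscheme is finite. So they are regular on $\widetilde H$. The polynomial $\psi$ generates the universal ideal on $(C-\{c,\infty\})\times\widetilde H$, since two flat families of divisors that agree generically are equal. Thus
$$\mathfrak z\longmapsto\psi_{\mathfrak z}^{-1}\,\widehat{\mathcal I}_{\mathfrak z,c}\subset E_I$$
is a morphism $\widetilde H\to X_I^0$ lifting the Abel map. It trivializes $\mathcal L$ on $\widetilde H$, whence
$$H^{2n}(H,\mathcal L)=H_c^{2n}(\widetilde H,\mathcal L)\cong R .$$

A point of $\widetilde H$ above $z$, on a branch of multidegree $m$, is sent to the lattice
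$$\prod_i(t-t_i)^{-m_i}\cdot\psi_{D'}^{-1}\,\mathfrak dA.$$
For multidegrees $m$ and $m'$, these lattices differ by $\sigma_1(m-m')$. So in our trivialization, the value of $l$ at such a point is $\kappa(m)$ times a unit independent of the point. The generator of the source is therefore sent to a unit times $\sum n_m\kappa(m)$. By Lemma 5.1, this sum is $\pm\Delta$. □

## 6. The case of finite coefficients

**PROPOSITION 6.1.** — *Assertion (B) holds.*

*Proof*: Let $G=T[N]$. The morphism $\pi:BG\to BT$ is a fiber product of $\mathbb G_m$-torsors whose Chern classes are divisible by $N$, hence zero. So the unit map from the constant sheaf to its derived direct image under $\pi$ splits. By the projection formula, $\pi^*$ is faithful. It is enough to prove (B) in $D(BG,R)$.

The group $G$ acts on $W_0$ by tensoring with $N$-torsion line bundles. Since $W^\circ[N]$ is étale over $B$, this action extends to an action on $W$ by translations, after shrinking $B$. Since $f$ is proper and $R$ is finite, the $G$-equivariant local system $\mathcal L$ also extends to $W$. We trivialize it along the zero section $o:B\to W^\circ$.

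Tensoring with a line bundle does not change the isomorphism class of the completed family at $c$. The identification of the normal bundle in Proposition 4.3 is therefore $G$-equivariant, and Lemma 2.1 applies to the Borel constructions for $G$.

Put $\mathcal K=Rf_*\mathcal L$. Let $B_{\bar\eta}$ be the geometric generic fiber of the map of strict henselizations $\mu:B_{(0)}\to\mathbb A^1_{(0)}$. Lemma 2.1 and proper base change give
$$K''\cong R\Gamma(W_0,R\Psi_w\mathcal L)\cong R\Gamma(B_{\bar\eta},\mathcal K)\quad\text{in }D(BG,R).\tag{6.1}$$
Forget the action for a moment. As $K'$ has no cohomology above degree $2\delta$, Proposition 5.2 gives
$$H^{2\delta}(B_{\bar\eta},\mathcal K)\cong R/\Delta R.\tag{6.2}$$

Let $\mathcal K_0$ denote $\mathcal K[2\delta](\delta)$ with trivial action of $G$. The cycle class of the zero section is a morphism $[o]:R\to\mathcal K_0$. By (6.2), we have $\Delta\cdot[o]=0$ on $B_{\bar\eta}$. By Lemma 6.2 below, on $B_{\bar\eta}\times BG$,
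$$\Delta\cdot\mathrm{id}_{\mathcal K}=\mathrm{conv}\circ(\Delta[o]\otimes\mathrm{id})=0 .$$
We conclude by (6.1). □

**LEMMA 6.2.** — *There is a morphism $\mathrm{conv}:\mathcal K_0\otimes^L\mathcal K\to\mathcal K$ on $B\times BG$ such that $\mathrm{conv}\circ([o]\otimes\mathrm{id})=\mathrm{id}$.*

*Proof*: Take the closure in $W\times_BW\times_BW$ of the graph of the action $W^\circ\times_BW\to W$. Let $\Gamma$ be its normalization, with projections $p_1,p_2,p_3$. It is irreducible of dimension $\dim W+\delta$, and
$$p_1^{-1}(W^\circ)=W^\circ\times_BW.$$
Let $G$ act on $\Gamma$ through the last two factors.

The generic fiber of $f$ is an abelian variety. By the Künneth formula for fundamental groups of proper varieties, the local system
$$p_1^*\mathcal L\otimes p_2^*\mathcal L\otimes p_3^*\mathcal L^{-1}$$
is trivial on the geometric generic fiber of $\Gamma\to B$. It is also trivial along the zero section, hence on the generic fiber. Since $\Gamma$ is normal, it is trivial on $\Gamma$.

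Normalize the resulting isomorphism $p_1^*\mathcal L\otimes p_2^*\mathcal L\cong p_3^*\mathcal L$ to be the identity on $p_1^{-1}(o)\cong W$. It is $G$-equivariant on this subscheme, hence on the connected scheme $\Gamma$.

Because $W$ is smooth, the fundamental class of $\Gamma$ defines a $G$-equivariant trace map
$$Rp_{3*}\,p_3^*\mathcal L[2\delta](\delta)\to\mathcal L .$$
Define conv by pulling back along $p_1$ and $p_2$, taking the cup product, and applying this trace.

The class $p_1^*[o]$ is supported on $p_1^{-1}(o)$. That subscheme is a section of $p_3$, it lies in the locus where $p_1$ and $p_3$ are smooth, and $p_2=p_3$ on it. So $p_1^*[o]$ is the cycle class of this section, which has trace $1$. The projection formula gives $\mathrm{conv}\circ([o]\otimes\mathrm{id})=\mathrm{id}$. □

## 7. The general case

*Proof of Theorem 1.1*: The complexes $K$ and $K'$ are perfect, and $K$, $K'$ and $g$ commute with extension of coefficients. So does the cohomology in the top degree $2\delta$. It is therefore enough to prove (A) and (B) for $R=\Omega[\Lambda_I]$.

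For every maximal ideal $\mathfrak p$ of this ring, the quotients $R/\mathfrak p^j$ are finite. So (A) and (B) hold over them, using the comparison theorem when $k=\mathbb C$.

Since $Z$ is irreducible, $H^{2\delta}(Z,\mathcal L)$ and the cokernel of $g$ in that degree are cyclic modules. Their annihilators have the same images as $0$ and $\Delta R$, respectively, in every $R/\mathfrak p^j$. They are thus equal to $0$ and $\Delta R$, which is (A).

Next, $\mathrm{End}(K'')=H^0(\mathcal E)$, where
$$\mathcal E=R\Gamma\bigl((\mathbb P^m)^I,\,K''^\vee\otimes^LK''\bigr)$$
and $m$ is large in terms of the Tor-amplitude of $K''$. The complex $\mathcal E$ is perfect and commutes with extension of coefficients. Hence the $\mathfrak p$-adic completion of $\mathrm{End}(K'')$ is $\varprojlim_j\mathrm{End}(K''\otimes^LR/\mathfrak p^j)$. The element $\Delta\cdot\mathrm{id}$ vanishes in all these completions, so it is zero. This is (B).

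Now let $R$ be arbitrary. Assertion (ii) is (A). Assertion (iii) follows from (B) and from $H^{2\delta}(K'')\cong R/\Delta R$.

For (i), represent $g$ by a map of bounded below complexes of injectives. Its cone is $K\oplus K'[1]$, with differential $d''=\left(\begin{smallmatrix}d&g\\0&-d\end{smallmatrix}\right)$. By (B), there is a homotopy $s$ with $d''s+sd''=\Delta$. Let $h$ be the lower left entry of $s$. The lower left entry of this equation says that $h$ is a map of complexes. The diagonal entries say that $gh$ and $hg$ are homotopic to $\Delta$. □

*Proof of Corollary 1.2*: Let $\mathcal O$ be the ring of integers of a finite extension of $\mathbb Q_\ell$. Assertions (A) and (B) pass to the limit over the rings $\mathcal O/\ell^j$, since all the groups involved are finite. In (a) we have $\Delta=2^r$, and $\mathcal L$ is trivial on $Z'$. This proves (a).

For (b), apply the theorem to the partition $J_1\amalg(I-J_1)$, for which $\Delta\neq0$. Then use the Künneth formula and induction on $p$. On each $Z_{J_a}$ the local system is trivial. □

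*Proof of Theorem 1.3*: We may assume $a\neq0$. Restrict to the subgroup $\mathbb G_m\subset T$ that acts by scalars on $E_{I_1}$ and trivially on $E_{I_2}$. It acts trivially on $Z'$. So the equivariant cohomology of $K'$ is $\mathsf H[y]$, where $\mathsf H=H^\bullet(K')$ and $y$ has degree two.

Fix $i\in I_1$ and $j\in I_2$, and localize $R$ at the prime $(\tau_i-\tau_j)$. This inverts every nonzero element of the subring $\Omega[\Lambda_{I_1}^0\times\Lambda_{I_2}^0]$, and $\mathsf H$ is induced from a module over that subring. So $\mathsf H$ becomes free of finite rank. Its part of degree $2\delta$ is nonzero, by Theorem 1.1(ii).

Let $\iota^*$ be restriction to $Z'$. By (2.2), $\iota^*g$ is multiplication by the equivariant Euler class of $U$. Up to sign, this class is a monic polynomial of degree $r$ in $y$. So $\iota^*g$ is injective on $\mathsf H[y]/\Delta\mathsf H[y]$. From
$$(\iota^*g)(hg')=\Delta\,\iota^*g'$$
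we deduce that $hg'=\Delta\varphi$ for some endomorphism $\varphi$ of $\mathsf H[y]$. Then
$$\Delta\,(h'g)\varphi=h'ghg'=\Delta a,$$
so $(h'g)\varphi=a$. These are square matrices over a domain and $a\ne0$, so we also have $\varphi(h'g)=a$.

Reduce this last identity modulo $y$, and apply it to a basis vector $v\in\mathsf H$ of degree $2\delta$. By Theorem 1.1(ii), $g(v)$ is divisible by $\Delta$. Hence so is $av$, and $(\tau_i-\tau_j)^{r_{ij}}$ divides $a$. The elements $\tau_i-\tau_j$ are pairwise non-associate primes of the factorial ring $R$, so $\Delta$ divides $a$. □
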